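\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rmk}[Thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\epsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Lop}{\mathcal{L}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\diam}{\operatorname{diam}}

\title[Birth of discontinuities in optimal transport]{Birth of discontinuities in optimal transport without the Ma--Trudinger--Wang condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
When a cost violates the weak Ma--Trudinger--Wang condition, optimal maps between smooth densities can be discontinuous. We determine, in every dimension, how a discontinuity appears at a nondegenerate first singularity. Along a smooth path of densities, the optimal map is a diffeomorphism just before the critical time. At time $t$ after it, the map jumps across an ellipsoidal disc of diameter comparable to $\sqrt t$, and the size of the jump has an explicit semi-ellipsoidal profile. Such first singularities exist exactly for the costs that violate the condition. In the plane they are stable under perturbation of the path.
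\end{abstract}

\maketitle

\section{Introduction}
Let $X,Y\subset\R^n$, $n\ge2$, carry densities $f,g$ of equal mass. The potential $u$ of the optimal map for a cost $-b(x,y)$ is a weak solution of
\begin{equation}\label{MA}\tag{MA}
\det\big(D^2u-\A(x,Du)\big)=\B(x,Du),
\end{equation}
the generated Jacobian equation with generating function $b(x,y)-v$. Its regularity is governed by the condition of Ma, Trudinger and Wang \cite{MTW}. Under the strong form of this condition, solutions are $C^{1,\alpha}$ even for rough source measures \cite{L,Liu}, and Jeong \cite{J} extended this to general generating functions. The weak form (A3w) suffices for densities bounded above and below, on suitably convex domains \cite{FKM,GK} and on closed manifolds \cite{O}.

However, (A3w) is restrictive. For a squared Riemannian distance it fails as soon as one sectional curvature is negative. When it fails, Loeper \cite{L} showed that some smooth densities have a discontinuous optimal map. His proof is by approximation, and it does not say how a discontinuity arises or what it looks like.

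The main theorem of this paper answers both questions at a nondegenerate first singularity. We deform the densities smoothly, and suppose that at $t=0$ the graph of the optimal map is smooth but acquires one vertical tangent, in the least degenerate way. For $t>0$ a hole then opens in the graph. The hole is asymptotic to $\sqrt t$ times an explicit ellipsoid. Its chords in one direction are the jumps of the map, and its chords in a second direction are the jumps of the inverse map. The form of this profile is the same for all costs. We also prove that such singular points exist if and only if (A3w) fails.

The proof starts from a smooth continuation of the graph past $t=0$, which folds over. For a scalar shock one would now cut the fold by the equal area rule. That gives the wrong answer here, because the graph folds over $X$ and over $Y$ at once. The correct cut solves a nonlocal obstacle problem, which we solve explicitly. The main difficulty is to compare this profile with the true solution, since sections and subdifferentials have no convexity without (A3w). We use a barrier that is a supersolution only at the points where it can have a global support (Lemma \ref{maxprin}). The same barrier for the dual potential gives the opposite bound.

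We mention the closest earlier work. For general costs, optimal maps are smooth outside a closed null set \cite{DF}. Finer results are known for singularities caused by the shape of the target; see \cite{KiM,CLLLW,MR}. Continuous singular solutions of equations like \eqref{MA} go back to Heinz and Lewy (see \cite{S}, also for the partial Legendre transform), and Wu \cite{Wu} recently gave examples for the relativistic cost. The view of the graph as a Lagrangian submanifold is from \cite{KM,KMW}. Our solution of the obstacle problem adapts ideas from the ellipse laws for anisotropic interaction energies \cite{CS,Mo}. To our knowledge, the onset of discontinuity has not been described before.

\section{Setting of the problem}

\subsection{Conditions for the cost}
Smooth means $C^\infty$. The sets $X,Y$ are compact connected domains with smooth boundary. We write $\nu$ for the outer normal of $X$, and $d_Y$ for the signed distance to $\partial Y$, positive outside $Y$. We assume
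\begin{gather}
b\text{ is smooth near }X\times Y,\tag{Regular}\\
b_x(x,\cdot)\text{ and }b_y(\cdot,y)\text{ are injective},\tag{Twist}\\
\det b_{xy}\neq0.\tag{Nondeg}
\end{gather}
After a reflection, $\det b_{xy}>0$. Put $p=b_x(x,y)$ and $q=b_y(x,y)$, and write $y=\exp_x(p)$ for the inverse of the first relation. In \eqref{MA}, $\A=b_{xx}$ and $\B=\det(b_{xy})f(x)/g(y)$, evaluated at $y=\exp_x(p)$. The weak Ma--Trudinger--Wang condition, which we do \emph{not} assume, is
\begin{equation}\tag{A3w}
D^2_{pp}\A[\xi,\xi,\eta,\eta]\ge0\quad\text{whenever }\xi\perp\eta.
\end{equation}
It is invariant under changes of coordinates in $x$ and in $y$ \cite{L,KM}.

\subsection{Weak solutions}
All densities are smooth and positive, with $\int_Xf=\int_Yg$. We use the following standard facts \cite[Chapters 5, 10, 11]{V}. There are semiconvex potentials
\[
u(x)=\max_{y\in Y}\big(b(x,y)-v(y)\big),\qquad v(y)=\max_{x\in X}\big(b(x,y)-u(x)\big),
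\]
unique up to adding opposite constants, such that $T=\exp_x(Du)$ is the optimal map. Almost everywhere, $\M[u]:=D^2u-\A(x,Du)\ge0$ and \eqref{MA} holds. The same is true for $v$ and the inverse map. We set
\[
\Gamma=\{(x,y):u(x)+v(y)=b(x,y)\},\qquad\partial_bu(x)=\{y:(x,y)\in\Gamma\}.
\]
At an interior point, $\diam\partial_bu(x)>0$ means that $T$ has a discontinuity that cannot be removed.

If $(f_t,g_t)\to(f_0,g_0)$, then normalized potentials converge uniformly, by compactness and uniqueness. Hence
\begin{equation}\label{stab}
\text{every neighborhood of $\Gamma_0$ contains $\Gamma_t$ for small $t$.}
\end{equation}

\subsection{Critical pairs}
Let $\pi_X,\pi_Y$ be the projections of $\Gamma_0$ onto $X$ and $Y$.

\begin{Def}\label{crit}
The pair $(f_0,g_0)$ is \emph{critical} if:
\begin{enumerate}
\item $\Gamma_0$ is a smooth $n$-dimensional submanifold with boundary, and is the graph of a homeomorphism $T_0:X\to Y$;
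\item the Jacobian of $\pi_X$ vanishes at exactly one point, the \emph{singular point}, which is interior;
\item at this point the Hessian of the Jacobian is definite, and both projections have rank $n-1$.
\end{enumerate}
\end{Def}

Away from the singular point, $\M_0:=\M[u_0]=b_{xy}DT_0$ is smooth and positive definite. Moreover $\Gamma_0$ is Lagrangian for $dp\wedge dx$, and the form $g_0\,dy-f_0\,dx$ vanishes on it.

We fix affine coordinates. For any vector write
\[
x'=(x_1,\dots,x_{n-1}),\qquad x''=(x_2,\dots,x_{n-1}),\qquad x^\flat=(x_2,\dots,x_n).
\]
Place the singular point at $(0,0)$, with $b_{xy}(0,0)=I$. The tangent space of $\Gamma_0$ there is a limit of graphs of positive symmetric matrices. So, after a rotation, it is spanned by vectors $(\alpha_ie_i,\beta_ie_i)$ with $\alpha_i,\beta_i\ge0$. Exactly one $\alpha_i$ and one $\beta_i$ vanish. Reordering, and dilating $x_i$ and $y_i$ by reciprocal factors, we arrange
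\[
T_{(0,0)}\Gamma_0=\{x_n=0,\ y_1=0,\ y''=x''\},\qquad f_0(0)=g_0(0).
\]
We divide the densities by this common value. Adding functions of $x$ and of $y$ to $b$ does not change $\Gamma$, so we may also assume
\[
b=x\cdot y+\tfrac12K_0(x_n^2+y_1^2)+O(|x|^3+|y|^3),
\]
with $K_0$ so large that $b_{x_nx_n}>0$ and $b_{y_1y_1}>0$ on $X\times Y$.

The functions
\[
z=(x',p_n),\qquad z^*=(q_1,y^\flat)
\]
are both coordinates on $\Gamma_0$ near the origin, and they agree there to first order. To a function $\phi(z)$ we associate the points
\[
P_\phi(z)=(x,y),\qquad x=(z',\phi_n(z)),\quad y=\exp_x(-D'\phi(z),z_n).
\]
The form $x_n\,dp_n-p'\cdot dx'$ is closed on $\Gamma_0$. Hence near the origin $\Gamma_0$ is the image of $P_{w_0}$, where $w_0=x_np_n-u_0$ is a smooth function of $z$. The Jacobian of $\pi_X$ is
\[
\partial_n^2w_0(z)=Q(z)+O(|z|^3),
\]
with $Q$ a positive definite quadratic form. The setting is symmetric under exchanging $x$ with $y$ and the index $1$ with $n$. A star denotes the object obtained by this exchange.

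\subsection{Conditions for measures and main results}
Let $(f_t,g_t)$ depend smoothly on $t$, with $(f_0,g_0)$ critical. Let $\dot f,\dot g$ be the derivatives at $t=0$. For a function $\eta$ on $\Gamma_0$ put $\Lop\eta=\dv(f_0\M_0^{-1}D\eta)\,dx$. By Lemma \ref{linear}, the problem
\[
\Lop\eta_1=\pi_X^*(\dot f\,dx)-\pi_Y^*(\dot g\,dy),\qquad\M_0^{-1}D\eta_1\cdot\nu=0\ \text{ on }\partial X
\]
has a solution $\eta_1\in C^\infty(\Gamma_0)$, unique up to a constant. We define
\[
\lambda=\partial_{z_n}^2\eta_1(0).
\]
This is a linear functional of $(\dot f,\dot g)$. If it is not zero, we may reverse time so that $\lambda>0$.

Next we define an ellipsoid. For $\zeta\in\R^n$ let $\hat\zeta=(\zeta_1,\zeta_n)$, and complete the square: $Q(\zeta)=Q_0(\hat\zeta-L\zeta'')+Q_1(\zeta'')$. By Lemma \ref{profile}, there are a unique positive definite $2\times2$ matrix $S$ and a unique $\kappa>0$ such that, with $a(\omega)=\sqrt{\omega\cdot S\omega}$,
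\begin{equation}\label{S}
Q_0(\hat\zeta)=12\kappa\int_{\mathbb S^1}\frac{\omega_1^2\omega_2^2(\hat\zeta\cdot\omega)^2}{a^6}\,d\omega,\qquad
1=3\kappa\int_{\mathbb S^1}\frac{\omega_1^2\omega_2^2}{a^4}\,d\omega.
\end{equation}
Set
\[
\mathcal E(\zeta)=|S^{-1/2}(\hat\zeta-L\zeta'')|^2+Q_1(\zeta''),\qquad E=\{\mathcal E<1\}.
\]
For $\xi\in\R^{n-1}$, let $j(\xi)$ be the length of the chord $\{s:(\xi,s)\in E\}$. When the chord is not empty, let $s^\pm(\xi)$ be its endpoints.

\begin{Thm}\label{main}
Let $b$ satisfy (Regular), (Twist) and (Nondeg). Let $(f_t,g_t)$ be a smooth path such that $(f_0,g_0)$ is critical and $\lambda>0$.
\begin{enumerate}
\item For small $t<0$, the optimal map $T_t$ is a smooth diffeomorphism of $X$ onto $Y$.
\item For small $t>0$, $T_t$ is discontinuous. Let $\e=\sqrt{\lambda t}$, and let $X'\subset\mathring X$ be any compact neighborhood of $0$. Then, uniformly in $\xi\in\R^{n-1}$,
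\[
\sup\{\diam\partial_bu_t(x):x\in X',\ x'=\e\xi\}=\e\,j(\xi)+o(\e),
\]
where $\sup\emptyset=0$.
\item Uniformly for $\xi$ in compact subsets of $\{j>0\}$, there is a point $x=(\e\xi,O(\e^2))$ at which $\partial_bu_t(x)$ is within Hausdorff distance $o(\e)$ of the two points $\e(0,\xi_2,\dots,\xi_{n-1},s^\pm(\xi))$.
\end{enumerate}
The symmetric statements hold for the inverse map, with the chords of the same ellipsoid $E$ parallel to $e_1$.
\end{Thm}

For example, if $n=2$ and $Q=2|z|^2$, then $E$ is the unit disc and $j(\xi)=2\sqrt{(1-\xi^2)_+}$. The continued graph folds only on $\{Q<1\}$. So the set of jumps is $\sqrt2$ times wider than the equal area rule predicts.

The hypotheses can be met for every cost that violates (A3w).

\begin{Thm}\label{exist}
Let $b$ be smooth near $(x_0,y_0)$, with $\det b_{xy}\ne0$. There exist domains $X,Y$ and a critical pair with singular point $(x_0,y_0)$ if and only if (A3w) fails at $(x_0,y_0)$. For every critical pair, the functional $\lambda$ is not identically zero.
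\end{Thm}

In the plane, interior smoothness of the graph and the rank condition are automatic at a first singular time, and the whole picture is stable.

\begin{Prop}\label{plane}
Let $n=2$.
\begin{enumerate}
\item Let $(f_t,g_t)$ be any smooth path with $T_t$ smooth for $t<0$. Then $\Gamma_0$ is a smooth surface over $\mathring X$, on which both projections have rank at least one.
\item Let $(f_{t,s},g_{t,s})$ be a smooth family that satisfies the hypotheses of Theorem \ref{main} for $s=0$. Then for small $s$ it satisfies them at a time $t(s)$ near $0$.
\end{enumerate}
\end{Prop}

\section{Proof of the formation of discontinuities}
Constants $c,C>0$ do not depend on $t$. We extend the densities smoothly outside their domains, and write $\Delta_0=\partial_1^2+\partial_n^2$.

We use Jensen's lemma \cite[Lemma A.3]{CIL} in the following form. Suppose a semiconvex function $h$ has a local maximum at $\bar x$. Then there are $x^i\to\bar x$, outside any given null set, with $Dh(x^i)\to0$ and $D^2h(x^i)\le o(1)I$.

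\subsection{Smooth continuation of the graph}
Let $\Phi_t=g_t\,dy-f_t\,dx$. Then $P_\phi^*\Phi_t=F_t[\phi]\,dz$, where
\begin{equation}\label{F}
F_t[\phi]=\frac{g_t(y)}{\det b_{xy}}\det\Big(\frac{\partial p}{\partial z}-b_{xx}\frac{\partial x}{\partial z}\Big)-f_t(x)\phi_{nn}.
\end{equation}
This is a smooth function of $(t,z,D\phi,D^2\phi)$. At $t=0$, $z=0$, $\phi=w_0$, the matrix in \eqref{F} is $\operatorname{diag}(0,1,\dots,1)$. So the linearization of $F$ has principal part $-\Delta_0$ at that point.

Given $\eta\in C^\infty(\Gamma_0)$, extend it to a function $H$ that depends only on $z$ near the origin, and only on $x$ outside a slightly larger neighborhood. The Hamiltonian flow $\dot x=-H_p$, $\dot p=H_x$ at time $s$ changes $w_0$ to $w_0-s\eta$ in the first region, and $u_0$ to $u_0+s\eta$ in the second. The first variation of $\Phi_0|_{\Gamma_0}$ under this flow does not depend on the extension, because the flow is tangent to $\Gamma_0$ when $\eta=0$. Away from the origin it equals
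\[
\dv\big(f_0\,DT_0^{-1}b_{xy}^{-1}D\eta\big)\,dx=\Lop\eta.
\]

\begin{Lem}\label{linear}
Let $\alpha$ be a smooth $n$-form on $\Gamma_0$ and $e\in C^\infty(\partial X)$, with $\int\alpha=\int_{\partial X}e$. Then there is $\eta\in C^\infty(\Gamma_0)$, unique up to a constant, with $\Lop\eta=\alpha$ and $f_0\M_0^{-1}D\eta\cdot\nu=e$.
\end{Lem}
\begin{proof}
Near the origin, $\Lop\eta=\dv_z(\mathbf aD_z\eta)\,dz$, where
\[
\mathbf a=f_0\rho\,\mathbf g^{-1},\qquad\rho=\partial_n^2w_0,\qquad\mathbf g=(\partial_zx)^{T}b_{xy}\,\partial_zy.
\]
Since $-\Lop$ is the linearization of $F_0$, the matrix $\mathbf a$ is smooth and $\mathbf a(0)=e_1\otimes e_1+e_n\otimes e_n$. If $n=2$, $\Lop$ is therefore elliptic.

If $n\ge3$, the Schur complement of the $\{1,n\}$ block of $\mathbf a$ is $f_0\rho(\mathbf g'')^{-1}$. Here $\mathbf g''$ is the middle block of $\mathbf g$, and $\mathbf g''(0)=I$. By the Morse lemma, $\rho=\sum m_i^2$ for some local coordinates $m_i$. Hence $\mathbf a=\sum V\otimes V$ for a family of smooth vector fields $V$. This family consists of two fields that span $e_1,e_n$ at $0$, and of fields $m_iZ_k$, where the $Z_k$ span the middle directions. These fields and their first brackets span $\R^n$. By H\"ormander's theorem \cite{H}, $\Lop$ is hypoelliptic, and its Dirichlet form plus the squared $L^2$ norm controls a Sobolev norm of positive order.

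Thus the domain of the form embeds compactly in $L^2(\Gamma_0)$. The form vanishes only on constants, so a Poincar\'e inequality holds, and the Lax--Milgram theorem gives a weak solution. It is smooth by hypoellipticity, and by elliptic regularity at the boundary.
\end{proof}

\begin{Lem}\label{formal}
For every $N\ge3$ there is a smooth family of embeddings $i_t=(x_t,y_t):\Gamma_0\to\R^n\times\R^n$ with the following properties. The map $i_0$ is the inclusion, $i_t^*(p\cdot dx)$ is exact, $x_t=\pi_X$ near $\partial\Gamma_0$, and in every $C^k$ norm
\[
i_t^*\Phi_t=O(t^N),\qquad d_Y(y_t)=O(t^N)\ \text{ on }\partial\Gamma_0.
\]
\end{Lem}
\begin{proof}
Start with $i_t=i_0$. Suppose that the two errors are $t^m\alpha$ and $t^me$, up to higher order. By Stokes' theorem,
\[
\int x_t^*(f_t\,dx)=\int_Xf_t,\qquad\int y_t^*(g_t\,dy)=\int_Yg_t+t^m\int_{\partial Y}g_0e+O(t^{m+1}).
\]
So $\int\alpha=\int_{\partial Y}g_0e$. Composing $i_t$ with the flow of $\eta$ at time $t^m$ adds $\Lop\eta$ to $\alpha$ and $Dd_Y\cdot b_{xy}^{-1}D\eta$ to $e$. The last quantity, multiplied by $g_0$, is the boundary flux that corresponds to $f_0\M_0^{-1}D\eta\cdot\nu$ under $T_0$. By Lemma \ref{linear} we can cancel both errors. We repeat this until order $N$ is reached.
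\end{proof}

Let $\tilde\Gamma=i_t(\Gamma_0)$. Let $\tilde u$ be a primitive of $p\cdot dx$ on $\tilde\Gamma$, smooth in $t$ and equal to $u_0$ at $t=0$. On $\tilde\Gamma$ put
\[
\tilde v=b-\tilde u,\qquad\tilde w=x_np_n-\tilde u,\qquad\tilde w^*=y_1q_1-\tilde v.
\]
Outside any fixed neighborhood of the origin, and for small $t$, $\tilde u$ and $\tilde v$ are smooth functions of $x$ and $y$ respectively. We extend $\tilde v$ smoothly over the layer of width $O(t^N)$ along $\partial Y$ that may be missing. Both functions satisfy their equation and boundary condition up to $O(t^N)$. For $x\in\partial X$ and $0\le s\le c$,
\begin{equation}\label{oblique}
d_Y\big(\exp_x(D\tilde u+s\nu)\big)\ge cs-C|t|^N.
\end{equation}
Indeed, at $s=t=0$ the $s$-derivative is $D(d_Y\circ T_0)\cdot\M_0^{-1}\nu$, and $D(d_Y\circ T_0)$ is a positive multiple of $\nu$.

Near the origin, $\tilde w$ and $\tilde w^*$ are smooth functions of $z$ and $z^*$ respectively. The first step of Lemma \ref{formal} gives $\tilde w=w_0-t\eta_1+O(t^2)$, up to a constant. Also $g_t\tilde w^*_{11}\det(\partial z^*/\partial z)=f_t\tilde w_{nn}+O(t^N)$. Hence
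\begin{equation}\label{fold}
\tilde w_{nn}(z)\ \text{ and }\ \tilde w^*_{11}(z)\quad\text{both equal}\quad Q(z)-\lambda t+O(|z|^3+|t|^{3/2}).
\end{equation}

For $(x,y)$ near the origin, let $\dd$ be its distance to $\tilde\Gamma$. It is comparable to $|x_n-\tilde w_n(z)|+|p'+D'\tilde w(z)|$, and to the starred expression. Define
\[
\mathcal R(x,y)=x_np_n+y_1q_1-b-\tilde w(z)-\tilde w^*(z^*).
\]
Then $d\mathcal R$ is the sum of $(x_n-\tilde w_n)\,dp_n-(p'+D'\tilde w)\cdot dx'$ and the starred expression. So $\mathcal R$ and $d\mathcal R$ vanish on $\tilde\Gamma$, and
\begin{equation}\label{R}
|\mathcal R|\le C\dd^2,\qquad|z-z^*|\le C\big(\min\{|z|,|z^*|\}^2+|t|+\dd\big).
\end{equation}

\subsection{The profile}

\begin{Lem}\label{profile}
The system \eqref{S} has a unique solution. There are $k>0$ and functions $W,W^*\in W^{2,\infty}(\R^n)$ such that, with $\psi=k(1-\mathcal E)_+^2$,
\begin{equation}\label{obst}
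W+W^*=-\psi,\qquad Q-1+W_{nn}=Q-1+W^*_{11}=:\varrho.
\end{equation}
Here $\varrho=0$ in $E$, and $\varrho$ is continuous and positive outside $\overline E$. For large $|\zeta|$,
\[
|W|+|\zeta|(|W_1|+|W_n|)\le C|\zeta|^{-2},
\]
and the same holds for $W^*$.
\end{Lem}
\begin{proof}
The function
\[
S\mapsto\operatorname{tr}(Q_0S)+\int_{\mathbb S^1}\omega_1^2\omega_2^2(\omega\cdot S\omega)^{-2}\,d\omega
\]
is strictly convex on positive definite matrices. It tends to infinity as $|S|\to\infty$. It also does so at singular matrices, since $\omega_1^2\omega_2^2$ has only double zeros. Its unique critical point solves the first equation of \eqref{S} with $\kappa=1/6$. All solutions of that equation arise from this one by $(S,\kappa)\mapsto(\mu S,\mu^3\kappa)$, and exactly one of them solves the second equation.

Suppose first that $n=2$. Let
\[
\Theta(s)=|s|(s^2-1)_+^{3/2},\qquad\Xi(s)=\Theta(s)-s^4+\tfrac32s^2-\tfrac38.
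\]
Then $\Theta\in C^1$, and $\Theta''$ is locally integrable and positive for $|s|>1$. Also $\Xi(s)\to0$ as $|s|\to\infty$. For $r>1$, the substitution $\tau=r\sin\vartheta$ gives
\[
\int_0^{2\pi}\Theta(r\cos\vartheta)\,d\vartheta=4\int_0^{\sqrt{r^2-1}}(r^2-1-\tau^2)^{3/2}\,d\tau=\frac{3\pi}4(r^2-1)^2.
\]
The polynomial $\Theta-\Xi$ has this same integral for every $r$. Changing the variable to $S^{1/2}\omega/a(\omega)$, we obtain
\[
\int_{\mathbb S^1}\Xi\Big(\frac{\zeta\cdot\omega}a\Big)\frac{d\omega}{a^2}=-\frac{3\pi}{4\sqrt{\det S}}\,(1-\mathcal E(\zeta))_+^2.
\]
Define
\[
W=\kappa\int_{\mathbb S^1}\omega_1^2\,\Xi\Big(\frac{\zeta\cdot\omega}a\Big)\frac{d\omega}{a^2},\qquad
W^*=\kappa\int_{\mathbb S^1}\omega_2^2\,\Xi\Big(\frac{\zeta\cdot\omega}a\Big)\frac{d\omega}{a^2}.
\]
Then $W+W^*=-\psi$ with $k=3\pi\kappa/(4\sqrt{\det S})$. Since $\Xi''=\Theta''-12s^2+3$, \eqref{S} gives the rest of \eqref{obst}, with
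\[
\varrho=\kappa\int_{\mathbb S^1}\omega_1^2\omega_2^2\,\Theta''\Big(\frac{\zeta\cdot\omega}a\Big)\frac{d\omega}{a^4}.
\]
As $a$ is the support function of $E$, $\varrho$ vanishes in $E$ and is positive outside $\overline E$. By \eqref{obst},
\begin{equation}\label{lapW}
\Delta_0W=-\psi_{11}.
\end{equation}
Since $W\to0$ at infinity, $W=-\partial_1^2\mathcal N\psi$, where $\mathcal N$ is the planar Newtonian potential.

For $n\ge3$ we work on the planes $\zeta''=\mathrm{const}$. Let $W_0$ be the planar solution for $Q_0$. If $l^2:=1-Q_1(\zeta'')>0$, set $W=l^4W_0((\hat\zeta-L\zeta'')/l)$, and otherwise set $W=0$. Define $W^*$ in the same way. Then \eqref{obst}, \eqref{lapW} and the sign of $\varrho$ follow by scaling. Again $W=-\partial_1^2\mathcal N\psi$, with $\mathcal N$ acting in $\hat\zeta$. This formula gives the decay, and the continuity of $\varrho$ outside $\overline E$.

Finally, $D^\alpha W=-\partial_1^2\mathcal ND^\alpha\psi$, and for $|\alpha|\le2$ the function $D^\alpha\psi$ is a polynomial times $1_E$. The operator $\partial_1^2\mathcal N$ commutes with translations and dilations. So on each plane we are reduced to a polynomial density with bounded coefficients on a fixed ellipse. The potential of such a density has bounded second derivatives. Hence $W\in W^{2,\infty}(\R^n)$, and likewise $W^*$.
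\end{proof}

\subsection{A maximum principle near the singular point}
In this subsection and the next, $t>0$ is small, $N=3$, and $u=u_t$, $v=v_t$. Put
\[
\e=\sqrt{\lambda t},\qquad\zeta=z/\e,\qquad\sigma=\e^{4+1/8}.
\]
Near the origin $u$ is convex in $x_n$. For a small fixed $r_0$ define
\[
w(z)=\max_{|s|\le r_0}\big(sz_n-u(z',s)\big),
\]
and define $w^*$ from $v$ symmetrically. The maximizer tends to $0$ as $(z,t)\to0$. We have $u\ge b(\cdot,y)-v(y)$, and the right side is convex in $x_n$. So for $(x,y)$ near the origin $w(z)\le x_np_n-b(x,y)+v(y)$, that is,
\begin{equation}\label{key}
w(z)-\tilde w(z)\le\mathcal R(x,y)+v(y)-y_1z_1^*+\tilde w^*(z^*).
\end{equation}
Equality holds if $(x,y)\in\Gamma_t$.

Let $\chi$ be a smooth cutoff, equal to $1$ on $B_1$ and supported in $B_2$. Our barrier is
\[
\phi(z)=\tilde w(z)+\e^4\theta(\zeta),\qquad\theta=\chi(\zeta/\Lambda)W+\delta\beta,\qquad\beta=(R^2+|\zeta|^2)^\gamma,
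\]
where $\gamma=1/16$, $\delta=\e^{1/4}$ and $\Lambda=\e^{-1/5}$. We choose first $R$ large, with $E\subset B_{R/2}$, then a radius $r$ small, and finally $\e$ small. The derivatives $D\theta$ and $D^2\theta$ are bounded independently of $R$. For $|z|\le r$ we have $0\le\e^4\delta\beta\le C\sigma$.

\begin{Lem}\label{barrier}
Let $\beta_0=(R^2+|\zeta|^2)^{\gamma-1}$. Almost everywhere in $B_r$,
\[
\phi_{nn}\ge c\delta\e^2,\qquad\e^{-2}F_t[\phi]\le\psi_{11}(\zeta)-2\gamma^2\delta\beta_0.
\]
\end{Lem}
\begin{proof}
A direct computation gives $\Delta_0\beta\ge4\gamma^2\beta_0$ and $|D^2\beta|\le C\beta_0$ everywhere, and $D^2\beta\ge2\gamma^2\beta_0I$ on $B_R$.

We use \eqref{fold}. If $|\zeta|\ge R$, then $\phi_{nn}\ge Q(z)-C\e^2-C|z|^3\ge c|z|^2$. If $|\zeta|\le R$, then $\e^{-2}\phi_{nn}=\varrho+\delta\beta_{nn}+O(\e)\ge c\delta$.

For $\vartheta$ small in $C^{1,1}$, Taylor's formula gives
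\[
\big|F_t[\tilde w+\vartheta]-F_t[\tilde w]+\Delta_0\vartheta\big|\le C\big(|z|+t+|D^2\vartheta|\big)|D^2\vartheta|+C|D\vartheta|.
\]
We take $\vartheta=\phi-\tilde w$, and use $F_t[\tilde w]=O(\e^6)$, \eqref{lapW} and the decay of $W$. This gives
\[
\e^{-2}F_t[\phi]\le\psi_{11}-4\gamma^2\delta\beta_0+C(r+\e R)\delta\beta_0+C\e^4+C(\e\Lambda+\Lambda^{-4})1_{|\zeta|\le2\Lambda}.
\]
We have $\delta\beta_0\ge c\e^{9/4}$ for $|z|\le r$, and $\delta\beta_0\ge c\e^{13/20}$ for $|\zeta|\le2\Lambda$. Since $\e\Lambda=\Lambda^{-4}=\e^{4/5}$, the last three terms are absorbed.
\end{proof}

The term $\psi_{11}$ is positive in part of $E$, so $\phi$ is not a barrier for the differential equation. The next proof excludes those points by using that the supports of $u$ are global.

\begin{Lem}\label{maxprin}
The minimum of $w-\phi$ over $\overline{B_r}$ is attained on $\partial B_r$. The same holds for $w^*-\phi^*$.
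\end{Lem}
\begin{proof}
Suppose the minimum $m$ is attained at $\bar z=\e\bar\zeta\in B_r$. Let $(\bar x,\bar y)=P_\phi(\bar z)$.

\emph{Step 1: $\bar\zeta$ lies on a long chord of $E$.} By Lemma \ref{barrier}, the map $z\mapsto x=(z',\phi_n)$ is bi-Lipschitz near $\bar z$. The function $\varphi(x)=x_nz_n-\phi(z)$ is $C^{1,1}$, with $D\varphi=(-D'\phi,z_n)$.

By Legendre duality, $u(x)$ is the maximum of the concave function $s\mapsto x_ns-w(x',s)$. On a small interval around $\bar z_n$, this function is at most $x_ns-\phi(x',s)-m$. For $x=\bar x$ it is therefore larger at $\bar z_n$ than at the ends of the interval. So for $x$ near $\bar x$ its maximum lies in the interval. Hence $u\le\varphi-m$ near $\bar x$, with equality at $\bar x$. Every $y\in\partial_bu(\bar x)$ then has $b_x(\bar x,y)=D\varphi(\bar x)$, so $(\bar x,\bar y)\in\Gamma_t$.

Jensen's lemma gives points $x^i\to\bar x$ at which \eqref{MA} and Lemma \ref{barrier} apply, and $0\le\M[u]\le\M[\varphi]+o(1)I$. At the corresponding points $z^i=\e\zeta^i$,
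\[
F_t[\phi]=\frac{g_t\,\phi_{nn}}{\det b_{xy}}\big(\det\M[\varphi]-\B(x,D\varphi)\big)\ge-o(1).
\]
By Lemma \ref{barrier}, $\zeta^i\in E$ and $\psi_{11}(\zeta^i)\ge c\delta$ for large $i$. On a chord parallel to $e_1$ of half-length $l$, $\psi$ is a fixed multiple of $(l^2-\tau^2)^2$, where $\tau$ is the distance to the midpoint. So $\psi_{11}\le Cl^2$ there. Therefore $\bar\zeta\in\overline E$, and the chord through $\bar\zeta$ parallel to $e_1$ has half-length
\begin{equation}\label{long}
l\ge c\sqrt\delta.
\end{equation}

\emph{Step 2: the support at $\bar x$ cannot be global.} The point $(\bar x,\bar y)$ has $\dd\le C\e^3$. By \eqref{R}, its coordinate $\bar z^*$ equals $\bar z+O(\e^2)$. For $|\tau|\le R$ define $x(\tau)$ by
\[
b_y(x(\tau),\bar y)=\big(\e\tau,-D^\flat\tilde w^*(\e\tau,\bar y^\flat)\big).
\]
At $(x(\tau),\bar y)$ we have $z^*=(\e\tau,\bar y^\flat)$. Since $\tilde w^*_{11}=O(\e^2)$ on this segment,
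\[
\dd\le C|\bar y_1-\tilde w^*_1(\e\tau,\bar y^\flat)|\le C\e^3.
\]
By \eqref{R}, $\mathcal R=O(\e^6)$ and $z=\e(\tau,\bar\zeta^\flat)+O(\e^2)$. Set
\[
G(\tau)=\e^{-4}\big(v(\bar y)-m-\e\tau\bar y_1+\tilde w^*(\e\tau,\bar y^\flat)\big)-\theta(\tau,\bar\zeta^\flat).
\]
Then $|G'|\le C$. From \eqref{key} and $w\ge\phi+m$ we get $G\ge-C\e$. At $(\bar x,\bar y)$ both inequalities are equalities, which gives $G(\bar\zeta_1)\le C\e$.

Let $H(\tau)=G(\tau)-\psi(\tau,\bar\zeta^\flat)$. By \eqref{fold} and \eqref{obst},
\[
H''=\varrho-\delta\beta_{11}+O(\e).
\]
Translate and reflect $\tau$ so that the chord is $[-l,l]$ and $\bar\zeta$ corresponds to $\bar\tau\in[0,l]$. For $0<s\le l$ we have
\[
H(-l)\ge-C\e,\qquad H(l+s)\ge-C\e,\qquad H(\bar\tau)\le C\e.
\]
Moreover $H''\le-c\delta$ on $[-l,l]$, and $H''\le C$ on $[l,l+s]$. The Green function of $[-l,l+s]$ with pole $\bar\tau$ has integral at least $ls/6$ over $[-l,0]$, and at most $s^2/2$ over $[l,l+s]$. Hence
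\[
c\delta ls-Cs^2\le C\e.
\]
Taking $s$ to be a small multiple of $\delta l$ gives $\delta^2l^2\le C\e$. By \eqref{long}, $\e^{3/4}=\delta^3\le C\e$, which is false for small $\e$. The statement for $w^*$ follows by symmetry.
\end{proof}

\subsection{Global estimates for the potentials}
Let $U_s=\{(z',\partial_nw_0(z)):|z|<s\}$. These are neighborhoods of $0$ in $X$, and they do not depend on $t$.

\begin{Lem}\label{global}
After adding opposite constants to $u$ and $v$, we have
\[
u\le\tilde u+C\sigma\ \text{ on }X\setminus U_{r/8},\qquad w\ge\phi-C\sigma\ \text{ on }B_r,
\]
together with the symmetric bounds for $v$ and $w^*$.
\end{Lem}
\begin{proof}
Let $h=u-\tilde u$. Let $M$ and $M_1$ be its maxima over $X\setminus U_{r/8}$ and $X\setminus U_{r/2}$. For $z\in\partial B_r$, the definition of $w$ gives $\tilde w(z)-w(z)\le h(z',\tilde w_n(z))\le M_1$. By Lemma \ref{maxprin},
\begin{equation}\label{inner}
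w\ge\phi-M_1-C\sigma\quad\text{on }B_r.
\end{equation}
Take $x\in U_{r/2}\setminus U_{r/8}$ and $y\in\partial_bu(x)$. By \eqref{stab}, $z=z(x,y)$ is close to the coordinate of the point of $\tilde\Gamma$ over $x$. There $\tilde w_{nn}>0$ and $\phi\ge\tilde w$. So $\tilde u(x)\ge x_nz_n-\tilde w(z)$, and $h(x)\le\tilde w(z)-w(z)\le M_1+C\sigma$. Thus $M\le M_1+C\sigma$.

On $X\setminus U_{r/8}$, the matrix $(a^{ij})=\M[\tilde u]^{-1}$ is smooth and uniformly positive. The arithmetic-geometric mean inequality gives $\operatorname{tr}(\M[\tilde u]^{-1}\M[u])\ge n-C|Dh|-Ct^3$. Hence
\begin{equation}\label{subsol}
a^{ij}h_{ij}\ge-C|Dh|-Ct^3
\end{equation}
almost everywhere. As $h$ is semiconvex, this also holds in the sense of distributions.

Let $d$ be the distance to $\partial X$. Consider $h+\sigma e^{\mu d}$ on a thin collar $\{d\le d_0\}$, with $\mu$ large and fixed. By \eqref{subsol}, Jensen's lemma and $t^3=o(\sigma)$, it has no interior local maximum. Suppose it has a maximum at $x\in\partial X$, and take $y\in\partial_bu(x)$. Then $b(\cdot,y)-\tilde u+\sigma e^{\mu d}$ also has a maximum at $x$. So $b_x(x,y)=D\tilde u+s\nu$ with $s\ge\mu\sigma$, and $s$ is small by \eqref{stab}. By \eqref{oblique}, $y\notin Y$, a contradiction. So the maximum lies on $\{d=d_0\}$.

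It follows that $M-h\le C\sigma$ at some point of $\{d\ge d_0\}\setminus U_{r/2}$. This is a fixed compact subset of the connected open set $\mathring X\setminus\overline{U_{r/8}}$, on which $M-h\ge0$. We apply the weak Harnack inequality \cite[Theorem 8.18]{GT} to \eqref{subsol} along a chain of balls. For every compact subset $\mathcal K$ of that open set, we obtain
\begin{equation}\label{harnack}
\int_{\mathcal K}(M-h)\le C_{\mathcal K}\,\sigma.
\end{equation}
The same holds for $h^*=v-\tilde v$ and its maximum $M^*$.

Fix a small ball in $\mathring X\setminus\overline{U_r}$. For $x$ in this ball, $(x,T_tx)$ is close to the part of $\tilde\Gamma$ where $\M[\tilde u]$ is uniformly positive. Near that part $\tilde u+\tilde v\ge b$. So $h(x)+h^*(T_tx)\le0$, that is,
\[
M+M^*\le(M-h)(x)+(M^*-h^*)(T_tx).
\]
We integrate over the ball against $f_t$, and use \eqref{harnack} and the fact that $T_t$ pushes $f_t$ to $g_t$. This gives $M+M^*\le C\sigma$. Now replace $(u,v)$ by $(u-M,v+M)$ and use \eqref{inner}.
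\end{proof}

\begin{Prop}\label{expansion}
We have $|w-\tilde w|\le C\e^4$ on $B_{r/2}$. For each $K\ge R$ and small $\e$,
\[
|w(z)-\tilde w(z)-\e^4W(z/\e)|\le C_K\sigma\quad\text{on }B_{K\e}.
\]
The same holds for $w^*$.
\end{Prop}
\begin{proof}
The lower bounds are in Lemma \ref{global}. For $|z^*|\le3r/4$, let $(x,y)$ be the point associated with $\phi^*$ at $z^*$. Then $y_1=\phi^*_1(z^*)$ and $\dd\le C\e^3$. By \eqref{stab}, the maximum in $v(y)=\max_s(y_1s-w^*(s,y^\flat))$ is attained with $(s,y^\flat)\in B_r$. Since $\phi^*$ is convex in its first variable, Lemma \ref{global} gives $v(y)\le y_1z_1^*-\phi^*(z^*)+C\sigma$. By \eqref{key} and \eqref{R},
\[
w(z)-\tilde w(z)\le-\e^4\theta^*(z^*/\e)+C\sigma.
\]
The map $z^*\mapsto z$ is continuous. By \eqref{R} and Brouwer's theorem, every $z\in B_{r/2}$ is the image of some $z^*=z+O(|z|^2+\e^2)$. This proves the first bound. It also gives $w\le\tilde w+\e^4(W+\psi)+C_K\sigma$ on $B_{K\e}$.

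On each chord of $\e E$ parallel to $e_n$, the function $\tilde w+\e^4W$ is affine up to $O(\e^5)$, by \eqref{fold} and \eqref{obst}. Since $w$ is convex on the chord and $\psi$ vanishes at its ends, the term $\psi$ can be dropped.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}, parts (2) and (3)]
We use an elementary fact. If $k\ge0$ on a fixed ball, $|D^2k|\le C$, and $k$ is small at the center, then $|Dk|\le C\sqrt k$ at the center.

First let $x\in X'\setminus U_{r/4}$, and let $(x,\tilde y)\in\tilde\Gamma$. By Lemma \ref{global}, $u(x)\ge b(x,\tilde y)-v(\tilde y)\ge\tilde u(x)-C\sigma$. For $y\in\partial_bu(x)$, we apply the fact to $\tilde u-b(\cdot,y)+v(y)+C\sigma$. This gives $|y-\tilde y|\le C\sqrt\sigma=o(\e)$. So we only need to consider $x\in U_{r/4}$.

Let $x\in U_{r/4}$ and $y\in\partial_bu(x)$, so that $z=z(x,y)\in B_{r/3}$. The partial Legendre transform of $b(\cdot,y)-v(y)$ has bounded second derivatives. It touches $w$ from above at $z$, with gradient $(-p',x_n)$. We apply the fact to its difference with $\phi-C\sigma$, and use Proposition \ref{expansion}. We obtain
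\begin{equation}\label{near}
\dd\le C\e^2,\qquad\text{and}\qquad\dd\le C_K\sqrt\sigma\ \text{ if }|z|\le K\e.
\end{equation}
On $\Gamma_t$ we have $(w-\tilde w)(z)+(w^*-\tilde w^*)(z^*)=\mathcal R$. If $|z|\le K\e$, then \eqref{R}, \eqref{near} and Proposition \ref{expansion} give
\begin{equation}\label{hole}
\psi(z/\e)\le C_K\e^{1/8},\qquad x_n=O(\e^2),\qquad y=(0,z'',z_n)+O(\e^2).
\end{equation}

Let $I(x)$ be the interval between the two one-sided derivatives of $u$ in $x_n$. It contains $p_n(x,y)$ for all $y\in\partial_bu(x)$, and its endpoints are of this form. The function $w(x',\cdot)$ is affine on $I(x)$.

\emph{Upper bound.} Let $K$ be large. Suppose first that $\{x'\}\times I(x)$ contains a point outside $B_{K\e}$. We have $\tilde w_{nn}\ge cK^2\e^2$ outside $B_{K\e/2}$, and $|w-\tilde w|\le C\e^4$. Hence $|I(x)|\le C\e/K$, and by \eqref{near}, $\diam\partial_bu(x)\le C\e/K+C\e^2$.

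Otherwise, Proposition \ref{expansion} shows that a second primitive of $\varrho(x'/\e,\cdot)$ is affine up to $C_K\e^{1/8}$ on $I(x)/\e$. Recall that $\varrho$ is continuous and positive outside $\overline E$. So, for any $s>0$ and small $\e$, the rescaled segment contains no piece of length $s$ outside $(1+s)E$. Hence $|I(x)|\le\e j(x'/\e)+o(\e)$ uniformly. By \eqref{hole}, $\diam\partial_bu(x)=|I(x)|+O(\e^2)$. Letting $K\to\infty$ gives the upper bound in (2).

\emph{Lower bound.} Take $K=R$ in \eqref{hole}. On the chord of $E$ over $\xi$, the set $\{\psi>C_R\e^{1/8}\}$ is an interval $J$ of length $j(\xi)-o(1)$, uniformly in $\xi$. If $J$ is empty there is nothing to prove. Otherwise pick $s\in J$, and let $x=(\e\xi,x_n)$, where $x_n$ is the maximizer in the definition of $w(\e\xi,\e s)$. Then $\e s\in I(x)$. By \eqref{hole}, neither endpoint of $I(x)$ lies in $\e J$. So $I(x)\supset\e J$.

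Together with the upper bound, this shows that the endpoints of $I(x)$ are $\e s^\pm(\xi)+o(\e)$, uniformly where $j$ is bounded below. Now (2) and (3) follow from \eqref{hole}. The argument for the inverse map is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part (1)]
Let $t<0$, and take $N$ large in Lemma \ref{formal}. Below, $k$ denotes exponents that do not depend on $N$. By \eqref{fold}, $\tilde w_{nn}\ge c(|z|^2+|t|)$. So $x_t$ is a local diffeomorphism of degree one, and hence a diffeomorphism onto $X$. Thus $\tilde u\in C^\infty(X)$, with $\|\tilde u\|_{C^4}\le C|t|^{-k}$, and it solves \eqref{MA} up to $O(|t|^{N-k})$ in $C^1$. The matrix $\M[\tilde u]$ is nonsingular on $X$ and positive near $\partial X$. So $\M[\tilde u]\ge c|t|^kI$.

We look for $(u,\mu)\in C^{2,1/2}(X)\times\R$, with $\int(u-\tilde u)=0$, such that
\[
\log\det\M[u]-\log\B(x,Du)=\mu\ \text{ in }X,\qquad d_Y(\exp_xDu)=0\ \text{ on }\partial X.
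\]
Up to $O(|t|^{N-k})$, the linearization at $(\tilde u,0)$ is the conormal problem for
\[
f_t^{-1}\dv\big(f_t\M[\tilde u]^{-1}D\eta\big)-\mu.
\]
Its inverse has norm at most $C|t|^{-k}$. This follows from the energy estimate, and from Schauder estimates on balls whose radius is a fixed power of $|t|$. The second derivative of the nonlinear map is at most $C|t|^{-k}$ on a ball of radius $c|t|^k$. For large $N$, the contraction principle therefore gives a solution within $O(|t|^{N-k})$ of $\tilde u$. It is smooth by elliptic regularity.

The map $T=\exp_x(Du)$ is a local diffeomorphism that takes $\partial X$ diffeomorphically to $\partial Y$. So it is a diffeomorphism onto $Y$, and equality of the masses gives $\mu=0$.

It remains to check optimality. Let $y\in Y$, and let $x$ minimize $u-b(\cdot,y)$ on $X$. Since $u$ is uniformly close to $u_0$, the point $(x,y)$ is close to $\Gamma_0$. If $x$ is interior, then $y=T(x)$. If $x\in\partial X$, then $b_x(x,y)=Du+s\nu$ with $s\ge0$ small. Inequality \eqref{oblique} holds for $u$ with no error term, so $s=0$ and again $y=T(x)$. Hence the graph of $T$ is the contact set of $u$, and $T$ is optimal.
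\end{proof}

\subsection{Existence and stability of critical pairs}
Call a function \emph{flat} if it vanishes to infinite order at $0$. Suppose that $z\mapsto x$ is a smooth homeomorphism with Jacobian $\rho\ge c|z|^2$. Each $\partial/\partial x_i$ is $\rho^{-1}$ times a smooth vector field in $z$, so it preserves flatness. Hence a flat function of $z$ is a smooth function of $x$.

\begin{proof}[Proof of Theorem \ref{exist}]
We begin with $\lambda$. On Taylor series at $0$, $\Lop$ is $\Delta_0$ plus terms that lower the degree by at most one. Also $\Delta_0$ is surjective on homogeneous polynomials. By Borel's lemma there is $\eta=z_n^2-z_1^2+O(|z|^3)$, supported near $0$, with $\Lop\eta$ flat. Then $\Lop\eta=\pi_X^*(\dot f\,dx)$, where $\dot f$ is smooth and has integral zero. The path $(f_0+t\dot f,g_0)$ has $\lambda=2$.

For the equivalence, subtract $b(x,0)+b(0,y)-b(0,0)$ from $b$, and use $b_y(x,0)$ and $b_x(0,y)$ as new coordinates. Then $b=x\cdot y+O(|x|^2|y|^2)$ and $\A=O(|p|^2)$. Let $\q(z)$ be the quadratic part of $-\A_{11}(0,(0,z'',z_n))$, so that
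\[
\q_{nn}=-D^2_{pp}\A[e_1,e_1,e_n,e_n].
\]
Let $w=-\frac12|z''|^2+P_3+P_4+\cdots$, with $P_m$ homogeneous of degree $m$, and suppose $\partial_n^2P_3=0$. By \eqref{F}, the linear part of $F[w]$ is $-\partial_1^2P_3$. When it vanishes,
\begin{equation}\label{jet}
F[w]=\q-\sum_{1<i<n}(\partial_1\partial_iP_3)^2-\Delta_0P_4+O(|z|^3).
\end{equation}
For a critical pair, $F[w_0]=0$ and $\partial_n^2P_4=Q$. Applying $\partial_n^2$ to \eqref{jet} gives $\q_{nn}\ge\Delta_0Q>0$. So (A3w) fails.

Conversely, suppose that (A3w) fails, and choose the linear coordinates so that $\q_{nn}>0$. Put $Q=\frac14\q_{nn}|z|^2$ and $P_3=0$. We can choose $P_4$ with
\[
\partial_n^2P_4=Q,\qquad\partial_1^2P_4=\q-Q.
\]
Indeed, once the first equation is solved, the error in the second is affine in $z_n$, because $\Delta_0Q=\q_{nn}$. It is removed by a term affine in $z_n$. Solving for the higher terms as above, we get a smooth $w$ such that $F[w]$, computed with $f=g=1$, is flat.

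Let $(x,y)=P_w(z)$, $(\bar x,\bar y)=P_w(\bar z)$ and $\mathsf u=z_nw_n-w$. We claim that
\[
G(z,\bar z):=\mathsf u(z)-\mathsf u(\bar z)-b(x,\bar y)+b(\bar x,\bar y)>0
\]
for small $z\ne\bar z$. Write $d=z-\bar z$, $s=|z|+|\bar z|$ and $z^\circ=(z',\bar z_n)$. Then
\begin{align*}
G={}&\big[w(z^\circ)-w(z)+w_n(z)d_n\big]-\big[w(z^\circ)-w(\bar z)-D'w(\bar z)\cdot d'\big]\\
&-\big[b(x,\bar y)-b(\bar x,\bar y)-b_x(\bar x,\bar y)\cdot(x-\bar x)\big].
\end{align*}
We use Taylor's formula, modulo errors $O(s^2|d''||d|+s^3|d|^2)$. The last bracket is $-\frac12\q(\bar z)d_1^2$, and this cancels the contribution of $\q$ to $w_{11}$ in the second. What remains is
\[
\tfrac12|d''|^2+\int_0^1(1-\tau)\Big(d_n^2\,Q\big(z+\tau(z^\circ-z)\big)+|d'|^2Q\big(\bar z+\tau(z^\circ-\bar z)\big)\Big)d\tau.
\]
The longer of the two segments has length at least $|d|/\sqrt2$, and it has an endpoint of norm at least $cs$. So the integral is at least $cs^2|d|^2$. For small $s$, Young's inequality absorbs the errors, and the claim follows.

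The sum $G(z,\bar z)+G(\bar z,z)$ vanishes if $x=\bar x$ or $y=\bar y$. So $z\mapsto x$ and $z\mapsto y$ are injective on a small closed ball. Let $X$ and $Y$ be their images. Put $g_0=1$ and $f_0=1+F[w]/w_{nn}$, which is positive, and smooth in $x$ by flatness. The map $x\mapsto y$ pushes $f_0$ to $g_0$. By the claim, its graph is exactly the contact set of $\mathsf u$ and $b-\mathsf u$. So $(f_0,g_0)$ is critical.
\end{proof}

\begin{proof}[Proof of Proposition \ref{plane}]
(1) Add a multiple of $|x|^2$ to $b$ so that $\A\ge I$. For $t<0$, let $U$ be the Legendre transform of $u_t$ on an interior ball. Then $0<D^2U\le I$, and
\[
1-\operatorname{tr}(\A D^2U)+(\det\A-\B)\det D^2U=0.
\]
The derivative of the left side in $D^2U$ is $-\A+(\det\A-\B)\operatorname{cof}D^2U$. It is bounded, and by the equation its determinant is $\B\ge c$. So the equation is uniformly elliptic along $U$. Nirenberg's two-dimensional $C^{2,\alpha}$ estimate \cite[Section 17.3]{GT} and Schauder theory bound all interior derivatives of $U$, uniformly in $t$.

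In the limit, the graph of the ordinary subdifferential of $u_0$ is the smooth surface $\{x=DU(p)\}$. Over $\mathring X$ this graph contains $\Gamma_0$. It is also contained in $\Gamma_0$, being a limit of the $\Gamma_t$. The two Jacobians vanish together on it, so neither projection can have rank zero.

(2) Write the exact Lagrangian surfaces near $\Gamma_0$ as graphs of $d\eta$ in a Weinstein neighborhood, whose fibers near the boundary are the sets $\{x=\mathrm{const}\}$. Consider the equations $\Phi_{t,s}=\mu\Omega$ on the surface and $d_Y=0$ on its boundary, where $\Omega$ is a fixed area form and $\mu\in\R$. Since $\Lop$ is elliptic, the implicit function theorem gives a solution that is smooth in all variables. Stokes' theorem gives $\mu=0$.

The Jacobian $w_{nn}$ of this solution has a unique nondegenerate minimum near the origin. Its minimum value is smooth in $(t,s)$, with $t$-derivative $-\lambda$ at $(0,0)$. So it vanishes along a curve $t(s)$, with negative $t$-derivative. On this curve $w$ is strictly convex in $z_n$, and $w^*$ in $z_1^*$. Hence both projections are locally injective of degree one, so they are homeomorphisms and the potential is $C^1$. The last paragraph of the proof of Theorem \ref{main}(1) shows that the surface is the contact set.
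\end{proof}

\begin{Rmk}
Theorem \ref{main} determines the jumps to leading order. We have not proved that the jump set is a single smooth hypersurface, and jumps of size $o(\sqrt t)$ are not excluded. We also do not treat first singularities that are degenerate or lie on the boundary, or generating functions that are nonlinear in $v$.
\end{Rmk}

\end{document}
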